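\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{runningexample}[theorem]{Running Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bS}{\boldsymbol{\mathcal{S}}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bh}{\boldsymbol{h}}
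\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\bo}{\boldsymbol{o}}
\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bdiese}{\boldsymbol{\#}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\wt}{\mathrm{wt}}

\title{Deciding identities between regular sequences\\ in abstract numeration systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider finitely many regular sequences, each given in its own abstract numeration system of exponential growth. We prove that it is decidable whether their generating series satisfy a given polynomial equation, and whether the complex or $p$-adic values of these series at algebraic points do. In particular, equality is decidable in the field generated by all morphic numbers of exponential growth, in all algebraic bases. Addition need not be recognizable, and no primitivity, Pisot or independence condition is required. The result holds in every dimension, provided that the components of each system have the same order of growth. For the equality of two unidimensional regular sequences, we remove the growth hypothesis altogether. Finally, we show that the Cauchy product cannot be replaced by the Hadamard product: it is undecidable whether a morphic set of exponential growth meets a $2$-recognizable set.
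\end{abstract}

\section{Introduction}

Allouche and Shallit~\cite{AS} introduced $b$-regular sequences as an unbounded counterpart of $b$-automatic sequences. These sequences are closed under sum, Cauchy product and Hadamard product, and linear algebra tells whether one of them is zero. Polynomial identities between $b$-regular sequences can therefore be proved or refuted by a machine.

The abstract numeration systems of Lecomte and Rigo~\cite{LR} represent the integers by the words of any infinite regular language. Their automatic sequences are exactly the morphic words~\cite{RM}. Charlier, Cisternino and Stipulanti~\cite{CCS} defined regular sequences in these systems by means of recognizable series, and recovered much of the classical theory in every dimension. Identity testing, however, meets two obstacles. First, addition is usually not recognizable, so the automata constructions behind the Cauchy product are unavailable. Second, there is usually no finite transducer converting one system into another. Even the equality of two morphic words is an old problem. It was settled for purely morphic words by Culik and Harju~\cite{CH} and for primitive morphisms by Durand~\cite{D}, and Zantema~\cite{Z} gave a sufficient criterion for arbitrary morphisms.

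The same question arises for numbers. A \emph{morphic number} is a sum $\sum_n f(n)\alpha^n$ where $f$ is morphic and $\alpha$ is algebraic with $0<|\alpha|<1$. Such numbers have been studied one at a time through the Subspace Theorem~\cite{ACL,KLOSW}. Relations between several of them belong to Mahler's method, since their generating series are specializations of Mahler functions of several variables~\cite{C}. For Mahler functions of one variable, and thus for automatic numbers, effective results are known; see~\cite{AF1} and the account in~\cite{B}. In several variables, Adamczewski and Faverjon~\cite{AF2} proved a lifting theorem, later refined by Brechler~\cite{B}. The theorem of~\cite{AF2} needs a regular point and an admissible transformation, and a general morphism provides neither.

In this paper, we solve the identity problem for systems of exponential growth. The input consists of regular sequences $f_1,\ldots,f_m$ with algebraic values, each in its own system, and of a polynomial $P$. Writing $F_i$ for the generating series of $f_i$, we decide whether
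\[
P\big(F_1(\balpha_1),\ldots,F_m(\balpha_m)\big)=0 .
\]
The coordinates of the arguments $\balpha_i$ may be algebraic numbers of absolute value less than $1$, or indeterminates, or more generally rational functions vanishing at the origin. To our knowledge, no algorithm was known even for the relation $F_1+F_2=F_3$ between the series of three morphic words.

The proof shows that every true identity has a finite certificate, namely an exact identity between finite blocks of the sequences along an arithmetic progression of lengths. Certificates are checked with Hilbert's basis theorem, as in~\cite{H,BDSW}. Their existence comes from an auxiliary polynomial, in the tradition of Mahler's method~\cite{AF2} and of the work of Corvaja and Zannier on analytic hypersurfaces~\cite{CZ}. We construct this polynomial on a Zariski closure of the blocks, so that no zero estimate is needed. We also allow it a much larger degree in the variables attached to slowly growing states, which is what removes primitivity. The algorithm tests a given identity: it does not list all of them, and we give no complexity bound.

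The paper is organized as follows. Section~\ref{Sec:Prelim} collects the background, and Section~\ref{Sec:WH} states the working hypothesis. In Section~\ref{Sec:Blocks}, we express the generating series in terms of blocks. In Section~\ref{Sec:Variety}, we attach an algebraic variety to these blocks. Section~\ref{Sec:Main} contains the characterization of identities (Theorem~\ref{The:Certificate}) and the main result (Theorem~\ref{The:Main}). In Section~\ref{Sec:Equality}, we decide the equality of unidimensional regular sequences in two arbitrary systems (Theorem~\ref{The:Equality}). In Section~\ref{Sec:Hadamard}, we prove that identities involving a single Hadamard product are undecidable (Theorem~\ref{The:Undecidable}).

\section{Preliminaries}
\label{Sec:Prelim}

Throughout, $\K$ is a number field.

\subsection{Abstract numeration systems}

An \emph{abstract numeration system} $\cS=(L,A,<)$ consists of an infinite regular language $L$ over an ordered alphabet. The words of $L$, in radix order, are $\rep_\cS(0),\rep_\cS(1),\ldots$, and $\val_\cS$ is the inverse map. We add a padding letter $\#$, smaller than all others, and extend $\val_\cS$ to $\#^*L$ by ignoring the padding. Let $g_\cS(h)$ be the number of words of $L$ of length at most $h$. In lexicographic order, the words of length $h$ of $\#^*L$ represent $0,\ldots,g_\cS(h)-1$.

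By the Perron--Frobenius theorem, $g_\cS(h)=\Theta(h^c\beta^h)$ for some computable $c\in\N$ and $\beta\ge1$. The system is \emph{exponential} if $\beta>1$, and \emph{polynomial} otherwise. A morphic word has \emph{exponential growth} if it is automatic in an exponential system. This is the case for the codings of $\sigma^\omega(a)$ whenever $|\sigma^h(a)|$ grows exponentially~\cite{RM}.

A language is \emph{slender} if it has boundedly many words of each length. A slender regular language is a finite union of languages of the form $uv^*w$~\cite{S}.

\subsection{Regular sequences}

Let $\bS=(\cS_1,\ldots,\cS_d)$ with $\cS_j=(L_j,A_j,<_j)$. A vector $\bn\in\N^d$ is represented by the $d$-tuple $\rep_{\bS}(\bn)$ of the representations of its components, padded on the left to a common length. Following~\cite{CCS}, a sequence $f\colon\N^d\to\K$ is \emph{$(\bS,\K)$-regular} if there are a row vector $\lambda$, a column vector $\gamma$ and a morphism $\mu$ into $\K^{r\times r}$ such that
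\[
f(\bn)=\lambda\,\mu(\rep_{\bS}(\bn))\,\gamma\qquad\text{for all }\bn\in\N^d .
\]
One may require the right-hand side to vanish on the words that are not representations. We let $\bdiese$ be the letter with all components equal to $\#$, and we put $\mu(\bdiese)=I$, so that additional padding is harmless. The \emph{generating series} of $f$ is $F(\bx)=\sum_{\bn}f(\bn)\bx^{\bn}$.

We use the following facts in dimension $1$; see~\cite{CCS,BR}. Regular sequences in a fixed system are effectively closed under linear combinations, Hadamard products, finite modifications and shifts in both directions. It is decidable whether such a sequence is zero. The sequence $n\mapsto n$ is regular in every system. A regular sequence over a finite field is automatic, so its fibers are recognizable.

\begin{runningexample}
Let $\cS$ be the base-$4$ system, and let $f$ be the characteristic sequence of the integers with digits in $\{0,1\}$. We may take $\lambda=\gamma=\mu(0)=\mu(1)=1$ and $\mu(2)=\mu(3)=0$. We will follow the classical identity $(1-x)F(x)F(x^2)=1$.
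\end{runningexample}

\subsection{Polynomial recurrences}

The next lemma is well known~\cite{H,BDSW}.

\begin{lemma}
\label{Lem:Hilbert}
Over a computable field, given a polynomial self-map $\psi$ of an affine space, a point $z$ and a polynomial $G$, it is decidable whether $G(\psi^n(z))=0$ for all $n\in\N$.
\end{lemma}

\begin{proof}
Using Gr\"obner bases, find $n$ such that $G\circ\psi^{n+1}$ lies in the ideal generated by $G,G\circ\psi,\ldots,G\circ\psi^n$. It exists by Hilbert's basis theorem. All further iterates lie in the same ideal, so it suffices to test the first $n+1$ values.
\end{proof}

\section{Working hypothesis}
\label{Sec:WH}

In Sections~\ref{Sec:Blocks} to~\ref{Sec:Main}, every system $\bS=(\cS_1,\ldots,\cS_d)$ satisfies
\begin{equation}
\tag{WH}
\exists\, c\in\N,\ \exists\,\beta>1,\ \forall j,\quad g_{\cS_j}(h)=\Theta(h^c\beta^h).
\end{equation}
This holds for $\cS$ and for $(\cS,\ldots,\cS)$ whenever $\cS$ is exponential. The parameters $d,c,\beta$ may vary from one sequence to another.

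In order to treat numbers and series together, we fix a field $\F$ with an absolute value $|\cdot|$ and a height $\hgt$, of one of two kinds.
\begin{itemize}
\item $\F=\K$, the absolute value comes from a given complex embedding or prime ideal, and $\hgt$ is the logarithmic Weil height.
\item $\F=\K(x_1,\ldots,x_n)$, $|a|=e^{-\mathrm{ord}(a)}$ where $\mathrm{ord}$ is the order at the origin, and $\hgt(a)$ is the larger of the degrees of the numerator and denominator of $a$. The completion of $\F$ then contains $\K[[x_1,\ldots,x_n]]$.
\end{itemize}
In both cases, for each polynomial $G$ over $\F$ and all $a\in\F^*$, we have the standard inequalities
\begin{equation}
\label{Eq:Height}
\hgt(G(z))\le\sum_i\deg_{z_i}(G)\,\hgt(z_i)+O_G(1),\qquad \big|\log|a|\big|\le C_\F\,\hgt(a).
\end{equation}

An \emph{instance} consists of a polynomial $P\in\F[y_1,\ldots,y_m]$ and, for $1\le i\le m$, a system $\bS_i$ satisfying (WH), an $(\bS_i,\K)$-regular sequence $f_i$, and a point $\balpha_i$ whose coordinates $\alpha\in\F$ satisfy $0<|\alpha|<1$. By (WH), $|f_i(\bn)|$ is bounded by a computable polynomial in $\bn$. Hence the \emph{value}
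\[
\xi=P\big(F_1(\balpha_1),\ldots,F_m(\balpha_m)\big)
\]
of the instance is defined in the completion of $\F$, and it can be approximated to any prescribed precision. The difficulty is to recognize when $\xi=0$.

\section{Blocks and tame series}
\label{Sec:Blocks}

\subsection{Fast and slow states}

We first consider one triple $(\bS,f,\balpha)$. For each $j$, take a DFA accepting $\#^*L_j$ whose initial state $o_j$ has a loop labeled by $\#$. The state sets are taken disjoint. Let $p$ be a common multiple of the lengths of the simple cycles of these automata. From now on, we read words by groups of $p$ letters, ordered lexicographically, we write $\#$ for $\#^p$, and we keep only the accessible and co-accessible states. Transitions may thus be undefined, and sums and products below are restricted to the words that can be read.

Let $\ell_q(h)$ be the number of words of length $h$ accepted from $q$. All strongly connected components containing a cycle are now aperiodic. Hence $\ell_q$ is either eventually zero or of order $h^{c_q}\beta_q^h$, with computable parameters. By (WH), and after replacing $\beta$ by $\beta^p$, all the $\ell_{o_j}$ have the order of $g(h)=h^c\beta^h$. By accessibility, $\ell_q=O(g)$ for all $q$.

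\begin{definition}
A state $q$ is \emph{fast} if $\ell_q=\Theta(g)$, and \emph{slow} otherwise, in which case $\ell_q=o(g)$.
\end{definition}

\subsection{Blocks}

For a word $w$ accepted from $q$, let $\rk_q(w)$ be the number of smaller words of the same length accepted from $q$. For a word $u$ and a state $q'$, let $\pi_q(u)_{q'}$ be the number of words $u'<u$ of length $|u|$ leading from $q$ to $q'$. Then
\begin{equation}
\label{Eq:Rank}
\rk_q(uw)=\sum_{q'}\pi_q(u)_{q'}\,\ell_{q'}(|w|)+\rk_{q\cdot u}(w).
\end{equation}
For a state $q$ of the $j$-th automaton and for a tuple of states $\bq=(q_1,\ldots,q_d)$, we put
\[
T_q(h)=\alpha_j^{\ell_q(h)},\qquad
B_{\bq}(h)=\sum_{\bw}\Big(\prod_{j=1}^d\alpha_j^{\rk_{q_j}(w_j)}\Big)\mu(\bw)\gamma\ \in\F^r,
\]
where $\bw$ ranges over the tuples of words of length $h$ such that $w_j$ is accepted from $q_j$. We call $B_{\bq}(h)$ a \emph{block}. With $\bo=(o_1,\ldots,o_d)$, the numbers $\lambda B_{\bo}(h)$ are partial sums of $F(\balpha)$ over boxes exhausting $\N^d$. Write $\pi_{\bq}(\bu)=\sum_j\pi_{q_j}(u_j)$. From~\eqref{Eq:Rank}, we get
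\begin{equation}
\label{Eq:Rec}
T_q(h+1)=\prod_aT_{q\cdot a}(h),\qquad
B_{\bq}(h+n)=\sum_{|\bu|=n}T(h)^{\pi_{\bq}(\bu)}\mu(\bu)B_{\bq\cdot\bu}(h).
\end{equation}
So $(T(h),B(h))$ is an orbit of a polynomial map, which acts monomially on the $T$-coordinates. Moreover, the definitions give
\begin{equation}
\label{Eq:Size}
\hgt(T_q(h))=\ell_q(h)\,\hgt(\alpha_j),
\end{equation}
and each coordinate of $B(h)$ has height $O(g(h))$ and absolute value $e^{O(h+1)}$.

\begin{runningexample}
The automaton has two states, both fast, with $\ell_q(h)=4^h$. For both, $T_q(h)=\alpha^{4^h}$ and $B_q(h)=\prod_{j<h}(1+\alpha^{4^j})$.
\end{runningexample}

Given an instance, we carry out this construction for each $i$, and we let $T$ and $B$ denote the resulting families of indeterminates. A variable $T_q$ is fast or slow according to $q$. For $\bh\in\N^m$, let $z(\bh)$ be the point whose $i$-th group of coordinates is $(T(h_i),B(h_i))$. For each $\be\in\N^m$, there is a computable polynomial map $\varphi^{\be}$ such that $z(\bh+\be)=\varphi^{\be}(z(\bh))$ for all $\bh$.

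\subsection{Tame series}

The \emph{fast degree} and the \emph{slow degree} of a monomial are its total degrees in the fast and in the slow variables. We let $\|G\|$ be the sum of the absolute values of the coefficients of a polynomial $G$. Fix an integer $\theta\ge1$, to be chosen large.

\begin{definition}
A series $\Psi=\sum_{\nu\ge0}\Psi_\nu$, where $\Psi_\nu\in\F[T]$ is homogeneous of fast degree $\nu$, is \emph{tame} if there is a constant $C$ such that each $\Psi_\nu$ has slow degree at most $(\nu+C)^\theta$ and satisfies $\|\Psi_\nu\|\le C^{\nu+1}$.
\end{definition}

Since $a^\theta+b^\theta\le(a+b)^\theta$, the tame series form a ring $\cT$ containing $\F[T]$. They converge absolutely when the slow variables have absolute value at most $1$ and the fast ones are small enough. We also decompose the elements of $\cT[B]$ according to the fast degree, and we write $\Psi_{<N}=\sum_{\nu<N}\Psi_\nu$.

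\begin{lemma}
\label{Lem:Phi}
For $\theta$ large enough, there is $\Phi\in\cT[B]$ such that $\Phi(z(\bh))=\xi$ whenever all components of $\bh$ are large, and
\[
\Phi_0=P\big(\lambda_1B_{\bo_1},\ldots,\lambda_mB_{\bo_m}\big).
\]
\end{lemma}

\begin{proof}
It suffices to treat $m=1$ and $P=y_1$. Put
\[
\Phi=\sum_{\bu}T^{\pi_{\bo}(\bu)}\lambda\mu(\bu)B_{\bo\cdot\bu},
\]
where $\bu$ ranges over the words that do not begin with $\bdiese$, including the empty word. Prefixing $\bu$ by $\bdiese$ does not change the corresponding term. So by~\eqref{Eq:Rec}, the terms with $|\bu|\le n$ add up to $\lambda B_{\bo}(h+n)$ at the point $z(h)$, and this tends to $F(\balpha)$.

It remains to estimate the terms. Let $a_j(n)$ be the number of words of length $n$ leading from $o_j$ to a fast state. Divide the equality $\ell_{o_j}(h+n)=\sum_{|u|=n}\ell_{o_j\cdot u}(h)$ by $g(h)$ and let $h\to\infty$. We get $a_j(n)\ge\varepsilon\beta^n$ for some $\varepsilon>0$ independent of $n$. If $|\bu|=n\ge1$, then some $u_j$ does not begin with $\#$, so it exceeds all words of length $n$ that do. Hence the fast degree $\nu$ of the term of $\bu$ satisfies
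\[
\nu\ge a_j(n-1)\ge\varepsilon\beta^{n-1}>0 .
\]
On the other hand, the degree of this term, the absolute values of its coefficients and the number of words of length at most $n$ are all $e^{O(n)}$. They are therefore bounded by a fixed polynomial in $\nu$. This gives tameness, and only the empty word contributes to $\Phi_0$.
\end{proof}

\section{The variety of blocks}
\label{Sec:Variety}

\subsection{Choice of the variety}

Let $g_i(h)=h^{c_i}\beta_i^h$ be the growth function of the $i$-th triple. We synchronize the $m$ systems by putting $\rho=\max_i\beta_i^2$ and, for large $s\in\N$,
\[
h_i(s)=\Big\lfloor\frac{s\log\rho-c_i\log s}{\log\beta_i}\Big\rfloor,\qquad z_s=z(\bh(s)).
\]
Then $g_i(h_i(s))=\Theta(\rho^s)$, and the increments $h_i(s+1)-h_i(s)$ are positive and bounded. There is $\eta>0$ such that, for all large $s$,
\begin{equation}
\label{Eq:Small}
|T_q(z_s)|\le e^{-\eta\rho^s}\quad\text{for all fast }q.
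\end{equation}
The slow coordinates of $z_s$ have absolute value at most $1$.

Once an ultrafilter $\cU$ on $\N$ is fixed, \emph{almost all $s$} means all $s$ in some member of $\cU$.

\begin{lemma}
\label{Lem:Variety}
There are a non-principal ultrafilter $\cU$ and a geometrically irreducible affine variety $X$ over $\F$ with the following properties.
\begin{enumerate}
\item A polynomial vanishes on $X$ if and only if it vanishes at $z_s$ for almost all $s$.
\item For infinitely many $j\ge1$, there is $\be_j\in\N_{\ge1}^m$ such that $\varphi^{\be_j}$ maps $X$ dominantly into itself and, for almost all $s$, we have $z_{s-j}\in X$ and $z_s=\varphi^{\be_j}(z_{s-j})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work over $\overline\F$. The Zariski closure of $\{z_s\colon s\ge n\}$ is a set $Z$ independent of $n$ for large $n$. Let $X_0$ be a component of $Z$ of maximal dimension. The sets $\{s\ge n\colon z_s\in X_0,\ G(z_s)\ne0\}$, where $G$ does not vanish on $X_0$, are nonempty and have the finite intersection property. Let $\cU$ contain them all.

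For $j\ge0$, the polynomials vanishing at $z_{s-j}$ for almost all $s$ form a prime ideal. It defines an irreducible variety $X_j\subseteq Z$, and this agrees with the notation $X_0$. The vector $\bh(s)-\bh(s-j)$ takes finitely many values, so it equals some $\be_j$ for almost all $s$. Then $\varphi^{\be_j}$ maps $X_j$ dominantly into $X_0$. By maximality of the dimension, $X_j$ is a component of $Z$. So one component $X=X_{j_0}$ occurs infinitely often, and we conclude by replacing $\cU$ with its image under $s\mapsto s-j_0$. The variety $X$ is defined over $\F$ because its $\F$-points are dense.
\end{proof}

For a function $G$ defined at $z_s$ for almost all $s$, let
\[
v(G)=\lim_{\cU}\,-\rho^{-s}\log|G(z_s)|.
\]
The value of $v$ at a finite sum is at least the least of its values at the terms. We have $v(T_q)\ge\eta$ for fast $q$ and $v(T_q)=0$ for slow $q$, and $v\ge0$ on $\F[T,B]$. In the next lemma, the slow degree is unrestricted.

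\begin{lemma}
\label{Lem:Liouville}
There is $C_0\ge\eta$ such that $v(G)\le C_0N$ for every $G\in\F[T,B]$ that does not vanish on $X$ and has total degree at most $N$ in the fast variables and the variables $B$.
\end{lemma}

\begin{proof}
We have $G(z_s)\ne0$ for almost all $s$. All coordinates of $z_s$ have height $O(\rho^s)$, and the slow ones have height $o(\rho^s)$ by~\eqref{Eq:Size}. Apply~\eqref{Eq:Height}.
\end{proof}

\subsection{Weights}

The $T$-coordinates of the points $z_s$ lie in a finitely generated multiplicative group. By Laurent's theorem~\cite{L}, the Zariski closure of any subset of a finitely generated subgroup of a torus, in characteristic zero, is a finite union of translates of subtori. So the closure of the projection of $X$ in the torus with coordinates $T$ is a translate of a subtorus by an $\F$-point.

Consequently, the functions $T_q^{\pm1}$ on $X$ generate a Laurent polynomial ring $\F[\Gamma]$, where $\Gamma$ is a free abelian group of finite rank. We write $\chi^\kappa$, $\kappa\in\Gamma$, for its monomials. Each $T_q$ is a constant multiple of some $\chi^\kappa$, and these $\kappa$ generate $\Gamma$. Let $E=\F(\Gamma)\subseteq\F(X)$ be the fraction field.

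The \emph{weight} $\wt(\kappa)=v(\chi^\kappa)$ is a homomorphism $\Gamma\to\R$. Write $\Gamma=\Gamma_0\oplus\Gamma_1$, where $\Gamma_0$ is its kernel, and put $E_0=\F(\Gamma_0)$. The weight orders $\Gamma_1$. Let
\[
\cH=E_0((\Gamma_1))
\]
be the field of Hahn series, that is, of series with well-ordered support. It contains $E$, and the least weight occurring in a series defines a valuation $\wt$ on it.

A monomial of fast degree $\nu$ has weight at least $\eta\nu$. So, when the terms of a tame series $\Psi$ are restricted to $X$, only finitely many of them lie below any given weight. Their sum is an element $\overline\Psi\in\cH$, and $\Psi\mapsto\overline\Psi$ is a ring homomorphism.

\begin{lemma}
\label{Lem:Weight}
For all $\Psi\in\cT$, we have $v(\Psi)\ge\wt(\overline\Psi)$.
\end{lemma}

\begin{proof}
Let $n\le\wt(\overline\Psi)$ be real and choose $N$ with $\eta N\ge n$. By tameness and~\eqref{Eq:Small}, $v(\Psi-\Psi_{<N})\ge\eta N\ge n$. All terms of $\Psi-\Psi_{<N}$ have weight at least $n$. Hence the restriction of $\Psi_{<N}$ to $X$ is a finite combination of monomials of weight at least $n$, and $v(\Psi_{<N})\ge n$.
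\end{proof}

\subsection{Irreducibility}

We must know that $X$ does not split into several branches over $\cH$. Statements of this kind are familiar in Mahler's method; see~\cite{AF2,B}. Here the monomials of weight zero need some care.

\begin{proposition}
\label{Pro:Domain}
The ring $\F(X)\otimes_E\cH$ is an integral domain.
\end{proposition}

\begin{proof}
Let $M$ be the algebraic closure of $E$ in $\F(X)$, a finite extension of $E$. Let $E'=\overline{E_0}(\Gamma_1\otimes\Q)$ be obtained by adjoining to $\overline{E_0}$ all roots of the monomials. The fields $E'$ and $\cH$ are linearly disjoint over $E$, as one sees inside $\overline{E_0}((\Gamma_1\otimes\Q))$. We will show that $M$ embeds in $E'$ over $E$. Then $M\otimes_E\cH$ is a field, and the result follows because $\F(X)$ is a regular extension of $M$.

\emph{Step 1: the branch locus is invariant.} Put $R_n=\overline\F[\frac1n\Gamma]$ and $R_\infty=\bigcup_nR_n$. Let $K_n$ and $K_\infty$ be their fraction fields, inside an algebraic closure of $\F(X)$. Fix $n$ such that $[MK_n:K_n]=[MK_\infty:K_\infty]$. Let $Q\in R_n$ be the product of the irreducible elements, taken up to units, at which $MK_n/K_n$ ramifies.

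Take $j$ as in Lemma~\ref{Lem:Variety}, and let $\sigma$ be the endomorphism of $\F(X)$ induced by $\varphi^{\be_j}$. Extend it to the algebraic closure so that it fixes $\overline\F$. There is an injective endomorphism $\psi_j$ of $\Gamma$ such that $\sigma(\chi^\kappa)$ is a constant multiple of $\chi^{\psi_j\kappa}$. Hence $\sigma(R_n)\subseteq R_n$, and $\sigma$ is an automorphism of $R_\infty$. Also $\sigma(M)\subseteq M$, so comparing degrees over $K_\infty$ shows that $\sigma$ is an automorphism of $MK_\infty$. It therefore permutes the height-one primes of $R_\infty$ that ramify in $MK_\infty$.

The ring $R_\infty$ is a union of finite \'etale extensions of $R_n$, and $MK_\infty=MK_n\otimes_{K_n}K_\infty$. So $Q$ has order $1$ at these ramified primes and order $0$ at all other height-one primes. The same then holds for $\sigma(Q)$. Thus $\sigma(Q)/Q$ is a unit of $R_n$, that is, a constant multiple of a monomial.

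\emph{Step 2: the branch locus has weight zero.} Let $\mathcal D$ be the finite set of differences of exponents occurring in $Q$. By Step~1, $\psi_j(\mathcal D)=\mathcal D$. Fix a norm on $\Gamma\otimes\R$. For almost all $s$, the number $\chi^\kappa(z_s)$ is a constant multiple of $\chi^{\psi_j\kappa}(z_{s-j})$. Since $\log|T_q(z_{s-j})|=O(\rho^{s-j})$, this gives
\[
|\wt(\kappa)|\le C\rho^{-j}\|\psi_j\kappa\|
\]
with $C$ independent of $j$ and $\kappa$. By linearity, this extends to $\frac1n\Gamma$. As $j$ is arbitrarily large, the weight vanishes on $\mathcal D$. After multiplication by a unit, we thus have $Q\in\overline\F[\frac1n\Gamma_0]\subseteq\overline{E_0}$.

\emph{Step 3.} By purity of the branch locus~\cite[X.3.1]{SGA}, the normalization of $R_n[1/Q]$ in $MK_n$ is \'etale over $R_n[1/Q]$. By Step~2, we may change the base to $\overline{E_0}[\frac1n\Gamma_1]$. We obtain a finite \'etale cover of a torus over an algebraically closed field of characteristic zero. Each connected component of such a cover is dominated by a power map of the torus. Hence $M$ embeds in $E'$.
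\end{proof}

\section{Deciding algebraic identities}
\label{Sec:Main}

\subsection{From one value to a formal identity}

Let $E[B]\subseteq\F(X)$ be the algebra generated by the functions $B$ on $X$. The series $\Phi$ of Lemma~\ref{Lem:Phi} has an image $\overline\Phi\in E[B]\otimes_E\cH$.

\begin{proposition}
\label{Pro:Vanishing}
If $\xi=0$, then $\overline\Phi=0$.
\end{proposition}

\begin{proof}
Suppose that $\xi=0$ and $\overline\Phi\ne0$. We construct a polynomial contradicting Lemma~\ref{Lem:Liouville}.

\emph{Step 1: sets of monomials.} For real $n\ge1$, let $\Omega(n)\subseteq\Gamma$ be the set of exponents of the restrictions to $X$ of the monomials in $T$ that have weight less than $n$, fast degree $\nu$ and slow degree at most $(\nu+n)^\theta$, for some $\nu$. These sets are nonempty and increasing, and $|\Omega(n)|$ grows at most polynomially.

Put $A=2C_0/\eta$. There is a constant $C_1$ such that
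\begin{equation}
\label{Eq:Doubling}
|\Omega(n)|\le C_1|\Omega(n/A)|\qquad\text{for all }n\ge A.
\end{equation}
Indeed, the exponent vectors defining $\Omega(n)$ lie in a box whose sides are $O(n)$ in the fast directions and $O(n^\theta)$ in the slow ones. Those defining $\Omega(n/A)$ include a box with sides of the same orders. Boundedly many translates of the second box cover the first, and this property passes to the images in $\Gamma$.

\emph{Step 2: multiplication by $\Phi$.} Let $D_0$ bound the degree of $\Phi$ in $B$. The dimension $H(D)$ of the $E$-span of the monomials of degree at most $D$ in $E[B]$ is eventually a polynomial in $D$. So we can fix $D\ge D_0$ such that $H=H(D)$ and $H'=H(D-D_0)$ satisfy
\begin{equation}
\label{Eq:Ratio}
H'/H>1-1/(2C_1).
\end{equation}
Let $U_1,\ldots,U_H$ and $V_1,\ldots,V_{H'}$ be monomials in $B$ forming bases of these two spans. Choose $\Delta\in\F[T]$, nonzero on $X$, such that on $X$ the product of $\Delta$ with any monomial in $B$ of degree at most $D$ is an $\F[T]$-linear combination of the $U_i$. We obtain tame series $a_{ij}$ such that
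\[
\Delta\Phi V_j=\sum_{i=1}^Ha_{ij}U_i\qquad(1\le j\le H'),
\]
both in $E[B]\otimes_E\cH$ and at $z_s$ for almost all $s$.

By Proposition~\ref{Pro:Domain}, the matrix $\overline a=(\overline{a_{ij}})$ has rank $H'$. It thus has a left inverse over $\cH$. Define the weight of a vector as the least weight of its entries. Then there is $C_2\ge1$ such that
\begin{equation}
\label{Eq:Inverse}
\wt(\overline a\,Y)\le\wt(Y)+C_2\qquad\text{for all }Y\in\cH^{H'}.
\end{equation}
We take $C_2$ larger than the tameness constants of the $a_{ij}$.

\emph{Step 3: the auxiliary polynomial.} Let $W(n)$ be the $\F$-span of the $\chi^\kappa$ with $\kappa\in\Omega(n)$. For $Y\in W(n)^{H'}$, remove from $\overline a\,Y$ all terms of weight at least $n+C_2$. By tameness and the inequality $a^\theta+b^\theta\le(a+b)^\theta$, the result lies in $W(n+C_2)^H$. By~\eqref{Eq:Inverse}, this linear map is injective. Its image has dimension $H'|\Omega(n)|$.

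By polynomial growth, there is $n>\max(A,2C_0D)$ such that
\[
|\Omega(n+C_2)|\le\big(1+1/(2C_1)\big)|\Omega(n)| .
\]
Together with~\eqref{Eq:Doubling} and~\eqref{Eq:Ratio}, this gives
\[
H'|\Omega(n)|+H|\Omega(n/A)|>H|\Omega(n+C_2)|.
\]
So the image contains a nonzero element of $W(n/A)^H$. In other words, there are $G_i,Y_j\in\F[T]$ such that the $G_i$ have fast degree at most $n/(A\eta)$, they do not all vanish on $X$, and the tame series
\[
\Psi_i=G_i-\sum_ja_{ij}Y_j
\]
satisfy $\wt(\overline{\Psi_i})\ge n$. Put $G=\sum_iG_iU_i$. It does not vanish on $X$, since the $U_i$ are independent over $E$.

\emph{Step 4: the contradiction.} For almost all $s$, we have $\Phi(z_s)=\xi=0$, and therefore $G(z_s)=\sum_i\Psi_i(z_s)U_i(z_s)$. Lemma~\ref{Lem:Weight} gives $v(G)\ge n$. But Lemma~\ref{Lem:Liouville} gives
\[
v(G)\le C_0\Big(\frac n{A\eta}+D\Big)=\frac n2+C_0D<n.\qedhere
\]
\end{proof}

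\subsection{Certificates}

\begin{theorem}[WH]
\label{The:Certificate}
The value $\xi$ of an instance is zero if and only if there are $\bh\in\N^m$, $\be\in\N_{\ge1}^m$ and polynomials $G_q\in\F[T,B]$ such that
\begin{equation}
\label{Eq:Certificate}
P\big(\lambda_1B_{\bo_1},\ldots,\lambda_mB_{\bo_m}\big)=\sum_{q\text{ fast}}T_q\,G_q
\end{equation}
holds at the point $z(\bh+n\be)$ for every $n\in\N$.
\end{theorem}

\begin{proof}
Suppose that~\eqref{Eq:Certificate} holds at these points. As $n\to\infty$, its left-hand side tends to $\xi$. Each $G_q$ is $e^{O(n)}$, whereas the fast variables decrease doubly exponentially. So $\xi=0$.

Conversely, suppose that $\xi=0$. Let $R$ be the image of $\F[T]$ in $\F[X]$, and let $J\subseteq R$ be the ideal generated by the fast variables. Each power $J^N$ is spanned over $\F$ by some of the monomials $\chi^\kappa$. Let $\mathcal M\subseteq\F[X]$ be the $R$-module generated by the monomials in $B$ of degree at most $D_0$. Choose an $E$-basis of its span and clear denominators. This gives an injective $R$-linear map $\iota\colon\mathcal M\to R^k$ for some $k$.

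For each $\nu$, we have $\Phi_\nu\in J^\nu\mathcal M$, so $\iota(\Phi_\nu)\in J^\nu R^k$. By Proposition~\ref{Pro:Vanishing}, $\sum_\nu\iota(\Phi_\nu)=0$ in $\cH^k$, and each monomial occurs in finitely many terms of this sum. Every monomial occurring in $\iota(\Phi_{<N})$ must then also occur in some $\iota(\Phi_\nu)$ with $\nu\ge N$. Hence $\iota(\Phi_{<N})\in J^NR^k$ for all $N$.

By the Artin--Rees lemma, $\iota(\mathcal M)\cap J^NR^k\subseteq J\,\iota(\mathcal M)$ for large $N$. So $\Phi_{<N}\in J\mathcal M$, and consequently $\Phi_0\in J\mathcal M$. This is an identity of the form~\eqref{Eq:Certificate} on $X$. By Lemma~\ref{Lem:Variety}, $X$ contains some $z(\bh)$ and is stable under some $\varphi^{\be}$ with $\be\in\N_{\ge1}^m$. It thus contains all the points $z(\bh+n\be)$.
\end{proof}

\begin{runningexample}
Take $\alpha_1=x$, $\alpha_2=x^2$ and $P=(1-x)y_1y_2-1$. With $\bh=(0,0)$ and $\be=(1,1)$, a certificate is
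\[
(1-x)\prod_{j<n}(1+x^{4^j})\prod_{j<n}(1+x^{2\cdot4^j})-1=-x^{4^n}.
\]
\end{runningexample}

\begin{theorem}[WH]
\label{The:Main}
Given an instance, it is decidable whether
\[
P\big(F_1(\balpha_1),\ldots,F_m(\balpha_m)\big)=0.
\]
\end{theorem}

\begin{proof}
We run two procedures in parallel. The first approximates $\xi$ and stops when it has shown that $\xi\ne0$. The second enumerates the triples $(\bh,\be,(G_q)_q)$ and tests the condition of Theorem~\ref{The:Certificate} by means of Lemma~\ref{Lem:Hilbert}. By that theorem, exactly one of them stops.
\end{proof}

Note that the variety $X$ and the ultrafilter play no part in the algorithm.

\subsection{Applications}

\begin{corollary}
Equality is decidable in the field generated by the morphic numbers of exponential growth, with algebraic digits and in all algebraic bases. If $\xi_1,\ldots,\xi_m$ are such numbers and are real, then the first-order theory of $(\R,+,\times,<,\xi_1,\ldots,\xi_m)$ is decidable, uniformly in their descriptions.
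\end{corollary}

\begin{proof}
Automatic sequences are regular, so the first claim is a case of Theorem~\ref{The:Main}. The sign of a nonzero real value is found by approximation. The second claim then follows from Tarski's quantifier elimination.
\end{proof}

\begin{corollary}
Let $f_1,\ldots,f_m\colon\N\to\K$ be regular in exponential systems, possibly all different. It is decidable whether a given polynomial equation over $\K(x)$ holds between the series $F_i$, their derivatives, and the images of these series under substitutions $x\mapsto x^k$.
\end{corollary}

\begin{proof}
The series $xF_i'(x)$ generates the regular sequence $n\mapsto nf_i(n)$. Apply Theorem~\ref{The:Main} with $\F=\K(x)$.
\end{proof}

The last corollary of this section involves addition, which need not be recognizable in any of the systems.

\begin{corollary}[WH]
\label{Cor:Sets}
Given sets $X,Y,Z\subseteq\N^d$, each recognizable in its own system, it is decidable whether $Z$ is the disjoint union of $X$ and $Y$, and whether $Z=X+Y$ with uniqueness of the decompositions. Given regular sequences $f\colon\N\to\K$ and $f'\colon\N^2\to\K$, it is decidable whether $f'(m,n)=f(m+n)$ for all $m,n$.
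\end{corollary}

\begin{proof}
Write $F_X,F_Y,F_Z$ for the series of the characteristic sequences, and $\widetilde F$ for that of $f'$. The three identities to be tested are $F_X+F_Y=F_Z$, $F_XF_Y=F_Z$ and $(x-y)\widetilde F(x,y)=xF(x)-yF(y)$.
\end{proof}

\begin{remark}
We do not know whether Theorem~\ref{The:Main} extends to polynomial systems. For series, it would then cover the identities between theta series such as $\sum_nx^{n^2}$. For numbers, it would cover $\sum_n2^{-n^3}$, whose transcendence is open.
\end{remark}

\section{Equality in arbitrary systems}
\label{Sec:Equality}

We now drop (WH) and work in dimension $1$. Letters are no longer read by groups. We show that a sequence which is regular in a polynomial system and in a second system either has a rational generating series or forces the two systems to share a family of pumped representations.

\begin{lemma}
\label{Lem:Runs}
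If $\cS$ is polynomial and $f$ is $(\cS,\K)$-regular, then there is a nonzero $Q\in\K[x]$ such that the coefficients of $QF$ vanish on arbitrarily long intervals.
\end{lemma}

\begin{proof}
Take a trim DFA accepting $\#^*L$. By polynomial growth, each strongly connected component is a single cycle or a state lying on no cycle. Choose a state $q$ with $\ell_q$ unbounded, such that $\ell_{q'}$ is bounded for every state $q'$ reachable from $q$ outside its component. Then $q$ lies on a cycle. Let $y$ be the label of this cycle, and let $t$ lead from the initial state to $q$.

The words accepted from $q$ that do not begin with $y$ form an infinite slender regular language. Suppose that infinitely many of them have a prefix of length $|y|$ smaller than $y$, and let $W$ be the set of those. The other case is symmetric, with the order reversed. Among the words of length $h$ accepted from $q$, the words $y^iw$ with $w\in W$ come first. They are sorted by increasing $i$, and then by $w$.

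Up to a finite set, $W$ is a finite union of languages $uv^*w$ in which all the words $v$ have the same length $p$, a positive multiple of $|y|$. Words of equal length from two such families compare in the same way for all large exponents. Put $z=y^{p/|y|}$, and let $h$ range over a suitable class modulo $p$. Apart from boundedly many, the words $y^iw$ then split into consecutive packets of a fixed size $b\ge1$, and the $j$-th word of the $n$-th packet is $z^nu_jv_j^{N-n}w_j$. Here $u_j,v_j,w_j$ are fixed, and $N\to\infty$ with $h$.

Prefixed by $t$, these words represent consecutive integers. The corresponding values of $f$ are
\[
\lambda\mu(t)\mu(z)^n\mu(u_j)\mu(v_j)^{N-n}\mu(w_j)\gamma .
\]
For $r\le n\le N-r$, they satisfy a linear recurrence in $n$ whose roots are the quotients of the nonzero eigenvalues of $\mu(z)$ by those of the $\mu(v_j)$, each taken $2r$ times. This recurrence is defined over $\K$ and independent of $N$ and $j$. We obtain $Q$ as a polynomial in $x^b$.
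\end{proof}

For an infinite set $X\subseteq\N$, the \emph{gap} at $n\in X$ is $n^+-n$, where $n^+$ is the next element of $X$. Let $X^\circ$ be the set of elements of $X$ at which a gap occurs for the first time.

\begin{lemma}
\label{Lem:Gaps}
Let $X$ be infinite and $\cS$-recognizable. Then $X^\circ$ is contained in a finite union of sets $\val_\cS(uv^*w)$ with $uv^*w\subseteq L$. In particular, it has $O(h)$ elements below $g_\cS(h)$. If $\cS$ is polynomial and the gaps of $X$ are unbounded, then it has $\Theta(h)$ such elements.
\end{lemma}

\begin{proof}
Take the product of the minimal DFAs of $\#^*L$ and $\#^*\rep_\cS(X)$. For $n\in X$, write the padded representation of $(n,n^+)$ as $(taw,ta'w')$ with letters $a<a'$. Replace $t$ by the least word, in radix order, that leads to the same state. This yields two consecutive elements of $X$ with the same gap, and it does not increase $n$. So if $n\in X^\circ$, then $t$ belongs to a fixed finite set.

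The representations of the pairs $(n,n^+)$ with $t$ in this finite set form a regular language. It is slender, because $t,a,a'$ and $|w|$ determine $w$ and $w'$: they are respectively the largest and the smallest completions into elements of $X$. Writing it as a finite union of languages with one star, and removing the padding from the first component, gives the first claim.

Along each of these languages, $n$ and $n^+$ are integer linear recurrence sequences, since $n\mapsto n$ is regular. If $\cS$ is polynomial, these sequences grow polynomially. They are then eventually polynomial on residue classes, by Kronecker's theorem. If the gaps are unbounded, one of the resulting polynomials for $n^+-n$ is nonconstant. For large $h$, this gives at least $\varepsilon h$ distinct gaps below $g_\cS(h)$, for some $\varepsilon>0$.
\end{proof}

\begin{proposition}
\label{Pro:Cuts}
Let $\cS$ be polynomial, and let $f$ be both $(\cS,\K)$-regular and $(\cS',\K)$-regular. Then either $F$ is rational, or there are languages $uv^*w\subseteq L$ and $u'v'^*w'\subseteq L'$, with $v$ and $v'$ nonempty, such that
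\[
\val_\cS(uv^nw)=\val_{\cS'}(u'v'^nw')\qquad\text{for all }n\in\N.
\]
\end{proposition}

\begin{proof}
Suppose that $F$ is not rational, and take $Q$ as in Lemma~\ref{Lem:Runs}. The sequence $\tilde f$ of coefficients of $QF$ is regular in both systems and has infinite support. Take linear representations of it that vanish outside $L$ and $L'$.

For a linear representation of dimension $r$ over any field, the spans of $\{\mu(w)\gamma\colon|w|\ge n\}$ decrease and are constant for $n\ge r$. So one nonzero coefficient at a word of length at least $r$ implies that there are infinitely many. Choose such a coefficient of $\tilde f$, and a prime ideal $\mathfrak p$ at which it is a unit and both representations are integral. Then
\[
X=\{n\in\N\colon\tilde f(n)\not\equiv0\bmod\mathfrak p\}
\]
is infinite, is recognizable in both systems, and has unbounded gaps.

Let $g_\cS(h)=\Theta(h^c)$. By Lemma~\ref{Lem:Gaps}, $X^\circ$ has $\Theta(N^{1/c})$ elements below $N$. The same lemma applied to $\cS'$ shows first that $\cS'$ is polynomial, and then that it has the same exponent $c$. After splitting into residue classes and dropping finitely many terms, $X^\circ$ is thus covered, in each system, by finitely many families $\val(uv^nw)$ that are polynomials of degree $c$ in $n$.

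By counting, there are two such polynomials $A$ and $A'$, one for each system, such that $A(n)=A'(n')$ has a solution $n'\in\N$ for a set of $n$ of positive upper density. As the degrees agree, $n'=an+b+o(1)$ for real constants $a>0$ and $b$. For some $t\ge1$, both $n$ and $n+t$ give solutions infinitely often, so $at$ is an integer. Then $n'-an\in\frac1t\Z$, so that $n'=an+b$ for all large solutions. Hence $A(n)=A'(an+b)$ identically. Starting from one large solution and moving by steps $(t,at)$ gives the required languages.
\end{proof}

\begin{theorem}
\label{The:Equality}
Given arbitrary abstract numeration systems $\cS$ and $\cS'$, an $(\cS,\K)$-regular sequence $f$ and an $(\cS',\K)$-regular sequence $f'$, it is decidable whether $f=f'$.
\end{theorem}

\begin{proof}
If both systems are exponential, apply Theorem~\ref{The:Main}. Otherwise, we search in parallel for an $n$ with $f(n)\ne f'(n)$ and for one of the following.
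\begin{enumerate}
\item Polynomials $Q\ne0$ and $Q_1$ such that $Q\sum_nf(n)x^n=Q_1=Q\sum_nf'(n)x^n$.
\item Languages $uv^*w\subseteq L$ and $u'v'^*w'\subseteq L'$, with $v$ and $v'$ nonempty, such that for all $n$,
\[
\sum_{j<\val_\cS(uv^nw)}f(j)x^j=\sum_{j<\val_{\cS'}(u'v'^nw')}f'(j)x^j .
\]
\end{enumerate}
Each of them implies $f=f'$. Conversely, if $f=f'$, one of them exists by Proposition~\ref{Pro:Cuts}.

The first condition is decidable by the closure properties recalled in Section~\ref{Sec:Prelim}. For the second, define $T$ and $B$ as in Section~\ref{Sec:Blocks} with $\alpha=x$. Let $C_q(w)$ be the sum defining $B_q(|w|)$, restricted to the words smaller than $w$. For each letter $a$,
\[
C_q(aw)=\sum_{a'<a}T^{\pi_q(a')}\mu(a')B_{q\cdot a'}+T^{\pi_q(a)}\mu(a)C_{q\cdot a}(w),
\]
where $T$ and $B$ are taken at $|w|$ and the terms with an undefined transition are omitted. So the values of $(T,B,C)$ at $v^nw$ form an orbit of a polynomial map over $\K(x)$. The left-hand side of the second condition is $\lambda C_o(uv^nw)$, a fixed polynomial in these values. The same holds in $\cS'$, and Lemma~\ref{Lem:Hilbert} applies.
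\end{proof}

Sequences with finitely many values give, as a special case, the equality of two morphic words.

\section{Hadamard products}
\label{Sec:Hadamard}

Within one system, the Hadamard product is the easier of the two products. Across systems, the situation is reversed. The proof lets a finite automaton see positions $i$ and $i/2$ of a word at the same time. That doubling destroys decidability in monadic arithmetic goes back to Robinson~\cite{R}.

\begin{lemma}
\label{Lem:Doubling}
Let $m\ge1$, $M=m+1$ and $b\ge M^2$. The set $X$ of the integers
\[
\sum_{j\ge0}x_j(Mb^{2j}+b^j),
\]
where $(x_j)$ is a finitely supported sequence in $\{0,\ldots,m\}$, is effectively recognizable in an exponential system.
\end{lemma}

\begin{proof}
Put $e=b^2-mM-1$, so that $e\ge m$, and define a morphism by
\[
\sigma(A)=(AW^{M-1}U^M)^mAW^eU^{e-m},\qquad\sigma(W)=W^{b^2}U^{b^2-b},\qquad\sigma(U)=U^b .
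\]
Consider the DFA with states $A,W,U$ in which the letter $i\ge0$ leads from $q$ to the $(i+1)$-th letter of $\sigma(q)$. The initial state is $A$ and the final states are $A$ and $U$. By induction,
\[
\ell_U(h)=b^h,\qquad\ell_W(h)=b^{2h}-b^h,\qquad\ell_A(h)=b^{2h}.
\]
Let $L$ consist of the accepted words that do not begin with $0$. This defines an exponential system, in which leading zeros act as padding.

A word leads from $A$ to $A$ exactly when each of its letters selects one of the $m+1$ occurrences of $A$ in $\sigma(A)$. Number these from $0$ to $m$. By~\eqref{Eq:Rank}, selecting occurrence $x_j$ with $j$ letters remaining contributes
\[
x_j\big(\ell_A(j)+(M-1)\ell_W(j)+M\ell_U(j)\big)=x_j(Mb^{2j}+b^j)
\]
to the value. So the words of $L$ leading to $A$ represent exactly $X$.
\end{proof}

\begin{theorem}
\label{The:Undecidable}
Given a set $X\subseteq\N$ recognizable in an exponential system and a $2$-recognizable set $Y\subseteq\N$, it is undecidable whether $X\cap Y=\emptyset$. Hence it is undecidable whether the Hadamard product of two morphic binary sequences is zero, and whether one morphic set is included in another.
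\end{theorem}

\begin{proof}
Consider a Turing machine with a one-way tape. Write its configurations as words over an alphabet $\Delta$, beginning with an end marker $\$$ that occurs nowhere else. Let $\sqcup$ be the blank symbol and let $\$\iota$ be the initial configuration. One step of the machine is given by a local rule $\delta\colon\Delta^3\to\Delta$.

Add a filler letter $\square$. Define $(a_i)_{i\ge2}$ by $a_2a_3=\$\iota$ and, for $i\ge2$,
\begin{equation}
\label{Eq:Rule}
a_{2i}a_{2i+1}=
\begin{cases}
a_i\,\square&\text{if }a_i\in\{\$,\square\},\\
\delta(a^-,a_i,a^+)\,\square&\text{if }a_i\notin\{\$,\square\}\text{ and }a^+\ne\$,\\
\delta(a^-,a_i,\sqcup)\,\delta(a_i,\sqcup,\sqcup)&\text{if }a_i\notin\{\$,\square\}\text{ and }a^+=\$.
\end{cases}
\end{equation}
Here $a^-$ and $a^+$ are the nearest letters other than $\square$ on the left and on the right of position $i$. We have $a_{2^t}=\$$ for all $t\ge1$. So whenever $a^+$ is needed, it occurs before position $2i$, and the recursion is well founded. Erasing the fillers from $a_{2^t}\cdots a_{2^{t+1}-1}$ gives the configuration at time $t-1$. Thus the machine halts if and only if some $a_i$ is a halting symbol.

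Identify $\Delta\cup\{\square\}$ with $\{1,\ldots,m\}$, and take $X$ as in Lemma~\ref{Lem:Doubling} with $b$ a power of $2$. Write a base-$b$ digit smaller than $M^2$ as $y+Mz$ with $0\le y,z\le m$. No carry occurs in the sum defining an element of $X$. Its digits therefore satisfy $y_i=x_i$ and $z_{2i}=x_i$ for all $i$.

Let $Y$ be the set of integers whose base-$b$ digits are smaller than $M^2$ and satisfy the following conditions. We have $y_2y_3=\$\iota$, and there is $i_0\ge2$ such that $y_{i_0}$ is a halting symbol. Moreover, at every even position $k$ with $4\le k\le i_0$, the word $y_ky_{k+1}$ is the one that~\eqref{Eq:Rule} produces from $z_k$ and from its nearest neighbors other than $\square$ among the letters $z$ at even positions. A finite automaton can check these conditions. So $Y$ is $b$-recognizable, and hence $2$-recognizable.

For an element of $X\cap Y$, induction gives $x_i=a_i$ for $2\le i\le i_0$, so the machine halts. Conversely, if $a_{i_0}$ is a halting symbol, put $x_i=a_i$ for $2\le i\le i_0+1$ and $x_i=0$ otherwise. This gives an element of $X\cap Y$.

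The remaining claims follow by considering the characteristic sequences of $X$ and $Y$, and the inclusion $X\subseteq\N\setminus Y$.
\end{proof}

Comparing with Corollary~\ref{Cor:Sets}, we see that for morphic sets of exponential growth one can decide whether $Z$ is the disjoint union of $X$ and $Y$, although one can decide neither whether $X$ and $Y$ are disjoint nor whether $X\subseteq Z$.

\end{document}
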